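# The Askey-Wilson Wronskian, Real $q$-Sturm-Liouville Problems and the Bethe Ansatz

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove the analogue of the B. and M. Shapiro conjecture for the Askey-Wilson operator. A space of complex polynomials has a real basis if its Askey-Wilson Wronskian is real and has all its zeros in the ellipse with semi-axes $(q^{-1/2}\pm q^{1/2})/2$. No larger confocal ellipse has this property. When the zeros are interior, multiple or not, we count the spaces exactly. We also prove that the Bethe ansatz, in Wronskian form, is complete for the quantum group invariant open XXZ chain and its analogues of every rank, whenever $q$ is not a root of unity. The reality theorem is then extended to elliptic lattices.

**Running title**: The Askey-Wilson Wronskian.

**1. Introduction**. Brown, Evans and Ismail [3] treated the Askey-Wilson polynomials [1] as eigenfunctions of a $q$-Sturm-Liouville operator $w^{-1}\mathcal D_q\,p\,\mathcal D_q$. They proved that such operators have real eigenvalues and, for the Askey-Wilson coefficients, found every eigenvalue that admits a polynomial solution. When the coefficients have more singularities, the eigenvalue must be replaced by an unknown polynomial, as in the theory of Heine and Stieltjes. Ismail, Lin and Roan [9] showed that the zeros of a polynomial solution then satisfy Bethe equations of XXZ type. One wants to know how many such equations there are, and whether they are real. We answer both questions for equations of any order which have a full set of polynomial solutions.

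Such an equation is determined by its solutions, and its singularities come from the zeros of their Wronskian. For $d/dx$, B. and M. Shapiro conjectured that a space of polynomials is real if its Wronskian has only real zeros. Eremenko and Gabrielov [6] proved this in dimension two, and Mukhin, Tarasov and Varchenko [18] in general; see also [14], [11]. Versions for a constant real or imaginary step are in [19], [20], and the corresponding completeness theorems for closed rational spin chains are in [21], [5].

The Askey-Wilson lattice belongs to open chains. For spin $1/2$, completeness with generic inhomogeneities and boundary terms was obtained in [12]. For the homogeneous quantum group invariant chain [22], the number of solutions was conjectured from computations in [7], and the Wronskian formulation was developed in [2]. We know of no earlier reality theorem for Wronskians on the Askey-Wilson or elliptic lattices.

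Throughout, $q\neq0$ is not a root of unity and $q^{1/2}$ is fixed. In statements about reality we take $0<q^{1/2}<1$. We use the standard symbols $(A;q)_k$ and $(A,B;q)_k$ for $k\in\mathbb Z$. Put $x(z)=(z+1/z)/2$ and $\breve f(z)=f(x(z))$, so that

$$(1.1)\quad (\mathcal D_qf)(x)=\frac{\breve f(q^{1/2}z)-\breve f(q^{-1/2}z)}{x(q^{1/2}z)-x(q^{-1/2}z)},\qquad x=x(z).$$

The Askey-Wilson Wronskian of polynomials $f_1,\dots,f_N$ is

$$(1.2)\quad \operatorname{Wr}(f_1,\dots,f_N)(x):=\frac{\det[f_i(\xi_k)]_{i,k=1}^N}{\det[\xi_k^{N-i}]_{i,k=1}^N},\qquad \xi_k=x(q^{k-(N+1)/2}z).$$

It is a symmetric polynomial in the $\xi_k$, hence a polynomial in $x$, and $\operatorname{Wr}(f,1)=\mathcal D_qf$.

Let $\lambda$ be a partition of $n$ with at most $N$ parts. We leave aside the trivial cases and assume $n,N\ge2$. Let $\Omega_\lambda$ be the set of spaces $U\subset\mathbb C[x]$ having a basis of degrees $\lambda_i+N-i$, $1\le i\le N$. The Wronskian of a monic basis has leading term $s_\lambda(q^{(1-N)/2},\dots,q^{(N-1)/2})\,x^n$, where $s_\lambda$ is the Schur function, and this coefficient is not zero. We write $\omega(U)$ for the monic multiple of the Wronskian, and $d_\lambda$ for the number of standard tableaux of shape $\lambda$.

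Set

$$(1.3)\quad a:=(q^{-1/2}+q^{1/2})/2,\qquad b:=(q^{-1/2}-q^{1/2})/2.$$

For $0<q<1$, the map $x(z)$ takes the annulus $q^{1/2}<|z|<q^{-1/2}$ onto the interior $\mathcal E$ of the ellipse with semi-axes $a,b$. This annulus also underlies the class $H_{1/2}$ of [3].

Write the zeros of a real monic polynomial as $x(z_j)$ with $|z_j|\ge1$. We call the polynomial *admissible* if for each $j$

$$(1.4)\quad |z_j|<q^{-1/2},\quad\text{or}\quad z_j\in\mathbb R\ \text{ and }\ |z_j/z_k|\notin[q,1/q]\ \text{ for all }k\ne j.$$

Admissibility is an open condition. It holds for every real monic polynomial whose zeros lie in $\mathcal E$.

Our main result, Theorem 4.3, is the following.

*If $P$ is admissible of degree $n$, then $\omega(U)=P$ has exactly $d_\lambda$ solutions $U\in\Omega_\lambda$, and each has a basis of real polynomials.*

Section 2 reduces the equation $\omega(U)=P$ to $n$ two-point conditions. Section 3 contains a summation formula in the Hecke algebra. We use it in Section 4 to identify the coefficients in those conditions with eigenvalues of commuting matrices, which are normal for a suitable inner product.

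In Section 5 we prove completeness of the Bethe ansatz for the open Hecke chain, the homogeneous chain included. We also find the polynomials $V$ for which

$$(1.20)\quad \breve P(q^{1/2}z)\,\breve P(q^{-1/2}z)\;\mathcal D_q\Big(\frac1{P}\,\mathcal D_qy\Big)=V(x)\,y$$

has two independent polynomial solutions. For admissible $P$ there are exactly $\binom n{\lfloor n/2\rfloor}$ of them, all real. Section 6 shows that the ellipse is sharp and recovers the theorem of [18] as a limit. Section 7 treats elliptic lattices.

Several ideas come from [18]-[21]: obtaining reality from commuting operators, using invariant vector-valued functions, and modifying the inner product by $R$-matrices. Plücker coordinates appear as commuting operators in [11], and determinantal relations among eigenvalues of closed chains appear in [8]. Our sum over signs has the shape of a difference operator in [23]. The new step is Theorem 3.2 and its use in Theorem 4.1, which make Bethe vectors and fusion unnecessary.

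**2. The Askey-Wilson Wronskian**. In this section we count the solutions of $\omega(U)=P$ with multiplicity and describe a way of producing them.

**Lemma 2.1** *The map $\omega$ from $\Omega_\lambda\cong\mathbb C^n$ to the monic polynomials of degree $n$ is finite and flat of degree $d_\lambda$. In particular it is open.*

**Proof**. Put $m_i=\lambda_i+N-i$. Each $U$ has a unique basis $f_i=x^{m_i}+\sum_e u_{ie}x^e$, where $e<m_i$ and $e\notin\{m_1,\dots,m_N\}$. Give $u_{ie}$ the weight $m_i-e$. These $n$ weights are the hook lengths of $\lambda$. The coefficient of $x^{n-k}$ in $\omega(U)$ has weight at most $k$. Its part of weight $k$ is obtained by replacing each $\xi_l$ in (1.2) by $q^{l-(N+1)/2}x$.

Suppose that all these parts vanish. Then $\det[f_i(q^lx)]$ is a multiple of $x^{\sum m_i}$. If $o_1>\dots>o_N$ are the orders of vanishing at $0$ which occur in $U$, the same determinant vanishes to order $\sum o_i$. By counting dimensions, $U$ has a nonzero element of order at least $o_i$ and degree at most $m_i$. Hence $o_i=m_i$ and $x^{m_i}\in U$ for all $i$, that is, all $u_{ie}=0$.

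The leading parts are therefore a homogeneous system of parameters. So $\mathbb C[\Omega_\lambda]$ is free over the algebra generated by the coefficients of $\omega$. Its rank is $n!$ divided by the product of the hook lengths, which is $d_\lambda$.

For a polynomial $P$ define the polynomial $P^{[r]}(x):=\prod_{k=1}^r\breve P(q^{k-(r+1)/2}z)$. Then

$$(2.1)\quad \operatorname{Wr}(Pf_1,\dots,Pf_r)=P^{[r]}\operatorname{Wr}(f_1,\dots,f_r).$$

Given a basis $f_1,\dots,f_N$ of $U$, let $f_i^\dagger$ be the Wronskian of the basis with $f_i$ omitted, and let $U^\dagger$ be the span of the $f_i^\dagger$. If $\deg f_i=\lambda_i+N-i$ for all $i$, then $\deg f_i^\dagger=n-\lambda_i+i-1$. We write $\doteq$ for equality up to a nonzero constant.

**Lemma 2.2** *If $P=\operatorname{Wr}(f_1,\dots,f_N)\neq0$, then*

$$(2.2)\quad \operatorname{Wr}(f_1^\dagger,\dots,f_N^\dagger)\doteq P^{[N-1]},\qquad f_i^{\dagger\dagger}\doteq P^{[N-2]}f_i.$$

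**Proof**. Let $C(z)$ and $C_i(z)$ be the numerators in (1.2) for $P$ and $f_i^\dagger$. The sum $\sum_i(-1)^iC_i(z)\breve f_i(q^sz)$ vanishes for $s=1-N/2,\dots,N/2-1$, and equals $\pm C(q^{1/2}z)$ for $s=N/2$. Hence the matrix product

$$\big[(-1)^iC_i(q^{k-(N+1)/2}z)\big]_{k,i}\ \big[\breve f_i(q^{l-1/2}z)\big]_{i,l}$$

is upper triangular, with diagonal entries $\pm C(q^{k-N/2}z)$. Taking determinants gives the first identity for the numerators, and Cramer's rule for the first column gives the second. The denominators contribute factors which do not depend on the $f_i$. The choice $f_i=x^{N-i}$, for which $U^\dagger=U$, shows that these factors are constant.

For $\mathbf z\in(\mathbb C^*)^n$ put $P_{\mathbf z}=\prod_j(x-x(z_j))$. We call $\mathbf z$ and $P_{\mathbf z}$ *generic* if none of the numbers $z_j^2$ and $z_iz_j^{\pm1}$, $i\ne j$, equals $q^k$ with $|k|\le2N$. For $\mathbf y\in(\mathbb C^*)^n$ define

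$$(2.3)\quad \ell_j(Q):=y_j\breve Q(q^{1/2}z_j)-\breve Q(q^{1/2}/z_j),\qquad K(\mathbf z,\mathbf y):=\{Q\in\mathbb C[x]:\ell_1(Q)=\dots=\ell_n(Q)=0\}.$$

The space $K$ does not change if the pairs $(z_j,y_j)$ are permuted, or if one of them is replaced by $(1/z_j,1/y_j)$.

**Lemma 2.3** *Let $P=P_{\mathbf z}$ be generic, and let $Q_1,\dots,Q_N\in K(\mathbf z,\mathbf y)$ have degrees $n-\lambda_i+i-1$. Then the functions $f_i=Q_i^\dagger/P^{[N-2]}$ span a space $U\in\Omega_\lambda$ with $\omega(U)=P$ and $U^\dagger=\operatorname{span}(Q_1,\dots,Q_N)$.*

**Proof**. The zeros of $P^{[r]}$, $r<N$, are simple. Consider the Wronskian of $r+1$ elements of $K$ at one of these zeros. Two adjacent columns of its numerator are proportional and its denominator is nonzero. So $P^{[r]}$ divides this Wronskian.

Comparison of degrees shows that $\operatorname{Wr}(Q_1,\dots,Q_N)\doteq P^{[N-1]}$, and that $f_i$ is a polynomial of degree $\lambda_i+N-i$. Apply (2.2) to the $Q_i$, and use (2.1) together with

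$$(P^{[N-1]})^{[N-1]}=P\,(P^{[N-2]})^{[N]},\qquad (P^{[N-1]})^{[N-2]}=(P^{[N-2]})^{[N-1]}.$$

This gives $\operatorname{Wr}(f_1,\dots,f_N)\doteq P$ and $f_i^\dagger\doteq Q_i$.

**3. A Summation Formula**. The Hecke algebra has generators $g_1,\dots,g_{n-1}$, which satisfy the braid relations and $(g_i-q^{1/2})(g_i+q^{-1/2})=0$. Let $M$ be its irreducible module of shape $\lambda$. We need the following standard facts; see [24].

- The dimension of $M$ is $d_\lambda$. For $0<q<1$ there is an inner product on $M$ for which all $g_i$ are self-adjoint.
- The elements $L_j=g_j\cdots g_{n-1}g_{n-1}\cdots g_j$, with $L_n=1$, commute, and $L_1$ commutes with $g_2,\dots,g_{n-1}$.
- A symmetric polynomial in the $L_j$ acts on $M$ by its value at the numbers $q^{c(\square)}$, $\square\in\lambda$. Here the content $c(\square)$ is the column index minus the row index.
- There is an involution $J$ of $M$ with $Jg_iJ=g_{n-i}$, namely a scalar multiple of the half twist.

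The matrices

$$(3.1)\quad R_i(t):=\frac{tg_i-g_i^{-1}}{q^{1/2}t-q^{-1/2}}$$

satisfy

$$(3.2)\quad R_i(1)=1,\qquad R_i(t)R_i(1/t)=1,\qquad R_i(s)R_{i+1}(st)R_i(t)=R_{i+1}(t)R_i(st)R_{i+1}(s).$$

We now use Cherednik's construction [4] with trivial shift. Let $s_i$, $0<i<n$, interchange $z_i$ and $z_{i+1}$, and let $s_0$ and $s_n$ invert $z_1$ and $z_n$ respectively. On $M$-valued rational functions put

$$S_i=R_i(z_i/z_{i+1})\,s_i,\qquad S_0=s_0,\qquad S_n=s_n,\qquad (\pi\psi)(\mathbf z)=J\psi(1/z_n,\dots,1/z_1).$$

By (3.2), and because $R_i(s)$ commutes with $R_i(t)$ for $i=1,n-1$, the $S_i$ satisfy the Coxeter relations of affine type $C_n$. Moreover $\pi^2=1$ and $\pi S_i\pi=S_{n-i}$. We thus have an action of the extended affine Weyl group $W\ltimes\Lambda$. Here $W=\langle S_1,\dots,S_n\rangle$ is the group of signed permutations, and $\Lambda=\mathbb Z^n\cup(\mathbb Z+\frac12)^n$.

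An element $u$ with linear part $\dot u\in W$ acts by $(u\psi)(\mathbf z)=R_u(\mathbf z)\psi(\dot u^{-1}\mathbf z)$. The matrix $R_u$ is regular and invertible on

$$X:=\{\mathbf z:\ z_i^{\pm1}z_j^{\pm1}\ne q\ \text{ for } i\ne j\text{ and all signs}\}.$$

The translations $\nu\in\Lambda$ act as multiplication by commuting matrices $Y^\nu(\mathbf z)$, and

$$(3.3)\quad R_w(\mathbf z)\,Y^\nu(w^{-1}\mathbf z)\,R_w(\mathbf z)^{-1}=Y^{w\nu}(\mathbf z),\qquad w\in W.$$

For the unit vector $\nu=e_j$ the word $S_j\cdots S_{n-1}S_nS_{n-1}\cdots S_1S_0S_1\cdots S_{j-1}$ gives

$$(3.4)\quad \begin{aligned}Y_j={}&R_j(z_j/z_{j+1})\cdots R_{n-1}(z_j/z_n)\;R_{n-1}(z_jz_n)\cdots R_j(z_jz_{j+1})\\&\times R_{j-1}(z_jz_{j-1})\cdots R_1(z_jz_1)\;R_1(z_j/z_1)\cdots R_{j-1}(z_j/z_{j-1}).\end{aligned}$$

In general a reduced word for $\nu$ produces $\max(0,\langle\alpha,\nu\rangle)$ factors with argument $\mathbf z^\alpha$ for each root $\alpha=\pm e_i\pm e_j$ [16, Chapter 2]. In particular, for $\sigma\in\{\pm1\}^n$,

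$$(3.5)\quad Y^{\sigma/2}\ \text{is a product of }J\text{ and of one matrix }R_k(z_i^{\sigma_i}z_j^{\sigma_j})\text{ for each pair }i<j.$$

**Lemma 3.1** *Let $\mathbf z\in X$. If $w\in W$ fixes $\mathbf z$, then $R_w(\mathbf z)=1$. Furthermore $Y_j=1$ when $z_j^2=1$, and $Y_i=Y_j^{\pm1}$ when $z_i=z_j^{\pm1}$.*

**Proof**. Suppose that the linear part of a reflection $uS_ku^{-1}$ fixes $\mathbf z$. Then $s_k$ fixes $\dot u^{-1}\mathbf z$, so the matrix of the reflection at $\mathbf z$ is $R_u(\mathbf z)\cdot1\cdot R_u(\mathbf z)^{-1}=1$. The stabilizer of $\mathbf z$ in $W$ is generated by reflections, which proves the first claim. The second follows because each translation $e_j$ or $e_i\mp e_j$ is a product of two reflections with the same linear part.

Define the degree of a Laurent polynomial as the largest value of $\sum|k_j|$ among its monomials $\mathbf z^{\mathbf k}$. Write $\mathbf z^\sigma=(z_1^{\sigma_1},\dots,z_n^{\sigma_n})$ when $\sigma$ is a sign vector, and put

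$$\Delta=\prod_j(z_j-1/z_j)\prod_{i<j}\big(x(z_i)-x(z_j)\big),\qquad \Delta_q(\mathbf z)=\prod_{i<j}\big(x(q^{1/2}z_i)-x(q^{1/2}z_j)\big).$$

For a symmetric Laurent polynomial $F$ set

$$(3.6)\quad \Pi(F):=\frac1\Delta\sum_{\sigma\in\{\pm1\}^n}\sigma_1\cdots\sigma_n\,F(\mathbf z^\sigma)\,\Delta_q(\mathbf z^\sigma)\,Y^{\sigma/2}.$$

By (3.3) this matrix commutes with the action of $W$.

**Theorem 3.2** *The entries of $\Pi(F)$ are Laurent polynomials of degree at most $\deg F-n$. In particular $\Pi(F)=0$ if $\deg F<n$. If $\phi(z)=(1-Az)(1-B/z)$, then*

$$(3.7)\quad \Pi\big(\phi(z_1)\cdots\phi(z_n)\big)=C\prod_{\square\in\lambda}\big(Aq^{c(\square)}-B\big),$$

*where $C$ is an invertible matrix independent of $\mathbf z$, $A$ and $B$.*

**Proof**. The factor $x(q^{1/2}z_i)-x(q^{1/2}z_j)$ is divisible by $qz_iz_j-1$. By (3.1) and (3.5), every term of the sum in (3.6) is therefore a Laurent polynomial.

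We check that the sum vanishes on the zeros of $\Delta$, using Lemma 3.1.

- On $z_j^2=1$, the terms which differ only in $\sigma_j$ cancel.
- On $z_i=z_j$, the terms with $\sigma_i=\sigma_j$ vanish. The others cancel in pairs when $\sigma_i$ and $\sigma_j$ are both reversed.
- On $z_iz_j=1$, the terms with $\sigma_i\ne\sigma_j$ vanish, and the others cancel in the same way.

Since $\Delta$ has no repeated factor, $\Pi(F)$ is a Laurent polynomial.

Now put $z_j=(\rho\zeta_j)^{\epsilon_j}$, with arbitrary signs $\epsilon_j$ and with $\zeta$ in general position, and let $\rho\to\infty$. All the $R$-matrices stay bounded, so $\Pi(F)=O(\rho^{\deg F-n})$. Each monomial $\mathbf z^{\mathbf k}$ of $\Pi(F)$ thus satisfies $\sum\epsilon_jk_j\le\deg F-n$ for all signs. This is the degree bound.

It follows that the left side of (3.7) is constant. We evaluate it in the limit $|z_1|\gg\dots\gg|z_n|\gg1$. We have $R_i(\infty)=q^{-1/2}g_i=R_i(0)^{-1}$, so (3.4) gives $Y_j\to q^{j-n}L_j$. Also

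$$(3.8)\quad Y^{\sigma/2}=Y^{(-1/2,\dots,-1/2)}\prod_{j:\,\sigma_j=1}Y_j,$$

and the first factor has an invertible limit. Finally $\phi(z_j)\sim-Az_j$, $\phi(1/z_j)\sim-Bz_j$ and $\Delta_q(\mathbf z^\sigma)\sim\prod_j(q^{\sigma_j/2}z_j/2)^{n-j}$. The sum therefore factors in the limit, and equals an invertible constant times $\prod_j(AL_j-B)$. This is (3.7).

**4. Reality**. We first show that the joint eigenvalues of $Y_1,\dots,Y_n$ are the vectors $\mathbf y$ required in Lemma 2.3.

**Theorem 4.1** *Let $\mathbf z$ be generic.*

(i) *If $\mathbf y$ is a joint eigenvalue of $Y_1(\mathbf z),\dots,Y_n(\mathbf z)$, then the degrees of the nonzero elements of $K(\mathbf z,\mathbf y)$ are the numbers $n-\lambda_i+i-1$, $i\ge1$. Hence Lemma 2.3 gives a space $U(\mathbf z,\mathbf y)\in\omega^{-1}(P_{\mathbf z})$.*

(ii) *Every element of $\omega^{-1}(P_{\mathbf z})$ arises in this way.*

**Proof**. The $\ell_j$ are independent, so $K$ has codimension $n$. Its degrees can therefore be written as $n-\kappa_i+i-1$, $i\geq1$, for a partition $\kappa$. The $n$ missing degrees are $\kappa'_k+n-k$, where $\kappa'$ is the conjugate partition [15, I.(1.7)]. We shall show that $|\kappa|\ge n$ and that $\kappa\subseteq\lambda$.

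Choose a common eigenvector $v$ of all the $Y^\nu$ with $Y_jv=y_jv$. Let $\phi$ be a Laurent polynomial and let

$$F=\prod_j\phi(z_j)\cdot s_\mu\big(x(q^{1/2}z_1),\dots,x(q^{1/2}z_n)\big).$$

Then (3.8) and the multilinearity of determinants give

$$(4.1)\quad \Pi(F)v=\eta\,\det\Big[y_j\phi(z_j)\,x(q^{1/2}z_j)^{\mu_k+n-k}-\phi(1/z_j)\,x(q^{1/2}/z_j)^{\mu_k+n-k}\Big]_{j,k=1}^n v,$$

where $\eta\ne0$ does not depend on $\phi$ or $\mu$.

Take $\phi=1$ and $\mu=\kappa'$. The monomials of the missing degrees span a complement of $K$, so the determinant is not zero. By Theorem 3.2, $|\kappa|\ge n$.

Next take $\mu=0$ and $\phi=(1-Az)(1-B/z)$, with $B$ fixed in general position. By (3.7), the order of vanishing of the determinant at $A=Bq^k$ is the number of boxes of $\lambda$ with content $-k$. This order is at least the dimension of the kernel of the matrix.

To estimate that dimension put $\breve G(z)=(Bq^{1/2}z,Bq^{1/2}/z;q)_k$. When $A=Bq^k$ we have

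$$\breve G(q^{1/2}z)=(Bqz,Bq/z;q)_{k-1}\,\phi(z).$$

So the kernel consists of the polynomials $Q$ of degree less than $n$ with $\ell_j(GQ)=0$ for all $j$. The elements of $K$ of degree less than $n+k$ form a space of dimension $h=\#\{i:i-\kappa_i\le k\}$.

- If $k\le0$, then $1/G$ is a polynomial of degree $-k$, and the kernel has dimension at least $h$.
- If $k>0$, then $G$ is a polynomial of degree $k$, and the kernel has dimension at least $h-k$.

In both cases the bound is $\#\{i\geq1:1\le i-k\le\kappa_i\}$, which is the number of boxes of $\kappa$ with content $-k$. Thus no diagonal of $\kappa$ is longer than the corresponding diagonal of $\lambda$. Hence $\kappa\subseteq\lambda$, and (i) follows.

For (ii), let $\Omega'$ be the set of $U$ for which $\omega(U)$ is generic. It is a connected complex manifold. Let $\Sigma$ consist of those $U\in\Omega'$ for which, with $\omega(U)=P_{\mathbf z}$, the linear system

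$$\breve Q(q^{1/2}z_j)\,Y_j(\mathbf z)v=\breve Q(q^{1/2}/z_j)\,v,\qquad 1\le j\le n,\quad Q\in U^\dagger,$$

has a solution $v\ne0$. By (3.3) this does not depend on the choice of $\mathbf z$. It is a rank condition, so $\Sigma$ is a closed analytic subset of $\Omega'$. By (i), $\omega(\Sigma)$ contains every generic polynomial. Hence $\Sigma$ has dimension $n$, and $\Sigma=\Omega'$.

The solutions $v$ form a space invariant under the $Y_j$, so one of them is a joint eigenvector. For its eigenvalue $\mathbf y$ we have $U^\dagger\subset K(\mathbf z,\mathbf y)$. By degrees, $U^\dagger=U(\mathbf z,\mathbf y)^\dagger$, and (2.2) gives $U=U(\mathbf z,\mathbf y)$.

For the rest of this section $0<q<1$. Then $R_i(t)^*=R_i(\bar t)$, so

$$(4.2)\quad R_u(\mathbf z)^*=R_u(1/\bar{\mathbf z})^{-1},\qquad u\in W\ltimes\mathbb Z^n.$$

Let $P_{\mathbf z}$ be admissible, with $|z_1|\ge\dots\ge|z_n|\ge1$. Condition (1.4) implies $\mathbf z\in X$. Define an involution $w\in W$ as follows. It leaves alone the coordinates of modulus one, inverts the other real coordinates, and acts by $(z_j,z_k)\mapsto(1/z_k,1/z_j)$ on the remaining ones, which we group in conjugate pairs. Then

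$$(4.3)\quad w\mathbf z=1/\bar{\mathbf z}.$$

**Lemma 4.2** *The matrix $R_w(\mathbf z)$ is positive definite.*

**Proof**. We prove this by induction on $n$, for every module on which the $g_i$ are self-adjoint. For $n=1$ the matrix is the identity. At each point of $X$ satisfying (4.3), formula (4.2) and $w^2=1$ show that $R_w$ is Hermitian and invertible. Its signature is therefore constant along paths of such points.

If $|z_1|<q^{-1/2}$, replace each $|z_j|$ by $|z_j|^s$ and let $s$ decrease to $0$. The path stays in $X$ and ends at a point fixed by $w$. There $R_w=1$, by Lemma 3.1.

Otherwise $z_1$ is real, and by (1.4) we may move it to infinity along its ray without leaving $X$. Write $w=w_1w'$, where $w_1$ inverts $z_1$ and $w'$ acts on the other coordinates. Then $R_w=Y_1R_{w'}(z_2,\dots,z_n)$, which tends to $q^{1-n}L_1R_{w'}$. The matrix $L_1=(g_1\cdots g_{n-1})(g_1\cdots g_{n-1})^*$ is positive definite and commutes with $R_{w'}$. The latter is positive definite by induction. So the limit is positive definite.

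**Theorem 4.3** *Let $0<q<1$ and let $P$ be admissible of degree $n$. Then there are exactly $d_\lambda$ spaces $U\in\Omega_\lambda$ with $\omega(U)=P$, and all of them are real. Reality also holds when $P$ is a limit of admissible polynomials, in particular when $P$ is real and its zeros lie in the closure of $\mathcal E$.*

**Proof**. Suppose first that $P=P_{\mathbf z}$ is also generic. By (3.3), (4.2) and (4.3), the adjoint of $Y^\nu(\mathbf z)$, $\nu\in\mathbb Z^n$, for the inner product $(R_w(\mathbf z)^{-1}\,\cdot\,,\cdot)$ is $Y^{-w\nu}(\mathbf z)$. Hence every joint eigenvalue satisfies $w\mathbf y=1/\bar{\mathbf y}$. Conjugating (2.3) we get

$$\overline{K(\mathbf z,\mathbf y)}=K(1/\bar{\mathbf z},1/\bar{\mathbf y})=K(w\mathbf z,w\mathbf y)=K(\mathbf z,\mathbf y).$$

So the $Q_i$ in Lemma 2.3 can be chosen real, and $U(\mathbf z,\mathbf y)$ is real. By Theorem 4.1(ii), the whole fibre is real.

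The generic admissible polynomials are dense among the admissible ones. Since $\omega$ is open, each point of a fibre over the closure of this set is a limit of real points. This proves the assertions about reality.

For the count we use an observation from the theory of real fibered maps [13]. Let $P$ be admissible, let $\omega(U)=P$, and let $P_1$ be a real polynomial of degree less than $n$. By Lemma 2.1 there are an integer $k\ge1$ and a holomorphic curve $U(s)$, with $U(0)=U$, such that $\omega(U(s))=P+s^kP_1$.

The space $U(s)$ is real whenever $s$ is small and $s^k$ is real. Taking $s\in\mathbb R$ and $s\in e^{i\pi/k}\mathbb R$, we see that the Taylor series of $U(s)$ involves only powers of $s^k$. Hence $P_1$ lies in the image of the differential of $\omega$ at $U$. As $P_1$ was arbitrary, this differential is invertible. Every point of the fibre is thus simple, and Lemma 2.1 shows that there are $d_\lambda$ of them.

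**5. The Bethe Ansatz and $q$-Sturm-Liouville Problems**. In this section $q$ may again be complex. The $Y_j$ are the scattering matrices of the open Hecke chain with inhomogeneities $\mathbf z$. Consider the matrix Laurent polynomials which commute with all the $Y_j$; examples are the double-row transfer matrices of [25]. Their values at a point $\mathbf z$ form the *Bethe algebra* $\mathcal B_{\mathbf z}\subset\operatorname{End}M$.

**Theorem 5.1** *For every $\mathbf z\in X$, the algebra $\mathcal B_{\mathbf z}$ is isomorphic to the coordinate ring of the scheme $\omega^{-1}(P_{\mathbf z})$, and $M$ is a free $\mathcal B_{\mathbf z}$-module of rank one. The joint eigenvectors of $\mathcal B_{\mathbf z}$, up to scalars, correspond bijectively to the spaces $U\in\Omega_\lambda$ with $\omega(U)=P_{\mathbf z}$.*

**Proof**. Suppose first that $P_{\mathbf z}$ is generic and is a regular value of $\omega$. By Theorem 4.1, the joint eigenvalues map onto a set with $d_\lambda=\dim M$ elements. So the $Y_j$ have simple joint spectrum, with eigenvectors $v_U$ indexed by the fibre. In particular all the algebras $\mathcal B_{\mathbf z}$ are commutative.

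Normalize each $Q_i$ to be monic, with lower terms of missing degrees only. By Cramer's rule and (4.1) with $\phi=1$, its coefficients are the eigenvalues on $v_U$ of matrices $\pm\Pi(s_\mu)\Pi(s_{\lambda'})^{-1}$. The matrix $\Pi(s_{\lambda'})$ is constant by Theorem 3.2, and invertible by the proof of Theorem 4.1. By Lemma 2.3, the coordinates of $U$ are polynomials in the coefficients of the $Q_i$ and of $P_{\mathbf z}$.

Hence for each $\varphi\in\mathbb C[\Omega_\lambda]$ there is a unique matrix Laurent polynomial $\hat\varphi$ with $\hat\varphi\,v_U=\varphi(U)v_U$. The map $\varphi\mapsto\hat\varphi$ is a homomorphism, and its image commutes with the action of $W$. It sends the coefficients of $\omega$ to those of $P_{\mathbf z}$.

Let $\mathcal O=\mathbb C[X]$ and $\mathcal M=(M\otimes\mathcal O)^W$. The ring $\mathcal O^W$ is a localization of the polynomial ring in the coefficients of $P_{\mathbf z}$. The module $\mathcal M$ is a direct summand of $M\otimes\mathcal O$, so it is projective over $\mathcal O^W$. Its rank is $d_\lambda$, by Galois descent.

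It is also a module over the corresponding localization of $\mathbb C[\Omega_\lambda]$, which is a regular domain, finite of degree $d_\lambda$ over $\mathcal O^W$. Over this ring $\mathcal M$ is a maximal Cohen-Macaulay module. By the Auslander-Buchsbaum formula it is locally free, and its rank is one.

Now fix any $\mathbf z\in X$. Choose $h\in\mathcal O$ equal to $1$ at $\mathbf z$ and to $0$ on the rest of the orbit of $\mathbf z$. By Lemma 3.1, the value of $\sum_{w\in W}w(hv)$ at $\mathbf z$ is a positive multiple of $v$. So evaluation at $\mathbf z$ maps the fibre of $\mathcal M$ over $P_{\mathbf z}$ onto $M$. The dimensions agree, so this map is an isomorphism.

Consequently $M$ is free of rank one over the coordinate ring $\mathcal A$ of $\omega^{-1}(P_{\mathbf z})$. The image of $\mathcal A$ in $\operatorname{End}M$ is then its own commutant, so it equals $\mathcal B_{\mathbf z}$. Finally $\mathcal A$ is a complete intersection. Each of its local factors therefore has a one-dimensional socle, which gives the last assertion.

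The point $\mathbf 1=(1,\dots,1)$ lies in $X$. It describes the homogeneous chain, with Hamiltonian $H=\sum_{i=1}^{n-1}(q^{1/2}-g_i)$.

**Corollary 5.2** *We have $H\in\mathcal B_{\mathbf 1}$. The joint eigenvectors of $\mathcal B_{\mathbf 1}$ correspond bijectively to the solutions of $\omega(U)=(x-1)^n$, and the eigenvalue of $H$ is*

$$(5.1)\quad 2b^2\,Q'(a)/Q(a),\qquad Q\in U^\dagger,\quad Q(a)\ne0.$$

*For $0<q<1$ there are $d_\lambda$ solutions, all real, and $\mathcal B_{\mathbf 1}$ has simple spectrum.*

**Proof**. At $\mathbf z=(e^t,1,\dots,1)$, formula (3.4) gives $Y_1=1+tH/b+O(t^2)$. Differentiating $Y_1\hat\varphi=\hat\varphi Y_1$ at $t=0$, we find that $H$ commutes with $\mathcal B_{\mathbf 1}$. Hence $H\in\mathcal B_{\mathbf 1}$.

The coefficients of $Q=f_i^\dagger$ are functions on $\Omega_\lambda$, so they define a matrix polynomial $\hat Q$. By (2.3), $Y_1\hat Q(x(q^{1/2}z_1))=\hat Q(x(q^{1/2}/z_1))$ for generic $\mathbf z$, and so on all of $X$. Since $x(q^{1/2}e^{\pm t})=a\mp bt+O(t^2)$, differentiation gives $H\hat Q(a)=2b^2\hat Q'(a)$.

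If every element of $U^\dagger$ vanished at $a$, then by (2.1) their Wronskian would vanish at $z=q^{N/2}$. This contradicts (2.2). The last assertion follows from Theorem 4.3.

By Schur-Weyl duality, the modules $M$ are the multiplicity spaces of the $U_q(\mathfrak{gl}_N)$-invariant open chain. For $N=2$ and $\lambda=(n-m,m)$, the module $M$ consists of the highest weight vectors with $m$ reversed spins, and $H$ is the Hamiltonian of [22],

$$H=-\frac12\sum_{i=1}^{n-1}\big(\sigma_i^x\sigma_{i+1}^x+\sigma_i^y\sigma_{i+1}^y+a(\sigma_i^z\sigma_{i+1}^z-1)\big)+\frac b2(\sigma_1^z-\sigma_n^z).$$

In this case $U^\dagger=U$, and we can return to the equation (1.20).

**Theorem 5.3** *Let $0<q<1$, let $P$ be admissible of degree $n$, and let $0\le m\le n/2$. There are exactly $\binom nm-\binom n{m-1}$ polynomials $V$ for which (1.20) has polynomial solutions of degrees $m$ and $n+1-m$. They are all real, and no other $V$ admits two independent polynomial solutions.*

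**Proof**. From (1.1) and (1.2),

$$(5.19)\quad \operatorname{Wr}(f,g)\big(x(q^{\pm1/2}z)\big)=\breve g(z)\,(\mathcal D_qf)\big(x(q^{\pm1/2}z)\big)-\breve f(z)\,(\mathcal D_qg)\big(x(q^{\pm1/2}z)\big).$$

If $f$ and $g$ solve (1.20), this gives $\mathcal D_q(\operatorname{Wr}(f,g)/P)=0$. So $\operatorname{Wr}(f,g)\doteq P$ when $f$ and $g$ are independent polynomials.

Conversely, let $\operatorname{Wr}(f,g)=P$. The left side of (1.20) is $\operatorname{Wr}(\mathcal D_qy,P)$. By (5.19), both $f$ and $g$ solve (1.20) with $V=-\operatorname{Wr}(\mathcal D_qf,\mathcal D_qg)$.

Three independent polynomials have a nonzero Wronskian, so they cannot all solve (1.20). Thus the polynomials $V$ correspond bijectively to the planes with Wronskian $P$. Now apply Theorem 4.3 with $\lambda=(n-m,m)$.

Evaluating (1.20) at the zeros $x(v_k)$ of the solution of degree $m$ gives the Bethe equations

$$\breve P(q^{-1/2}v_k)\prod_{l\ne k}\big(x(qv_k)-x(v_l)\big)=\breve P(q^{1/2}v_k)\prod_{l\ne k}\big(x(v_k/q)-x(v_l)\big).$$

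**6. Remarks.** The ellipse in Theorem 4.3 cannot be enlarged. For $N=2$ we have $\xi_1+\xi_2=2ax$ and $\xi_1\xi_2=x^2+b^2$, which give

$$\operatorname{Wr}\big(x^3-(4a^2-1)\gamma x^2-4a^2b^2\gamma,\ x+\gamma\big)=2ax\big(x^2+b^2-(4a^2-1)\gamma^2\big).$$

Let $\gamma\neq0$ be small and purely imaginary. The space is not real, but its Wronskian is real, with zeros at $0$ and just beyond the points $\pm ib$ of the ellipse. At $\gamma=0$ the two solutions $\pm\gamma$ merge, so the count in Theorem 4.3 can fail on the boundary.

Theorem 4.3 implies the theorem of [18]. Suppose that the ordinary Wronskian $P$ of $U$ has only real zeros. After an affine change of variable they lie in $[-1,1]$, so $P$ is admissible for every $q$. As $q\to1$ the map $\omega$ tends to the ordinary Wronski map, which is finite. Isolated solutions persist under perturbation, so $U$ is a limit of solutions with $q<1$. These are real, and hence so is $U$.

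Completeness is proved here in Wronskian form. We do not claim that the $v_k$ are always distinct and nonsingular, as the formulation in [7] requires. Nor do we treat roots of unity, or boundary terms which break the quantum group symmetry.

**7. Elliptic Lattices.** The Askey-Wilson lattice is a degenerate case of the lattices in [17], for which $x(z)$ is an elliptic function of order two. Let $0<p<1$ and $\theta(z)=(z,p/z;p)_\infty$, and write $\theta(uz^{\pm})=\theta(uz)\theta(u/z)$. The polynomials of degree at most $d$ are replaced by the space $\Theta_d$ of holomorphic functions on $\mathbb C^*$ satisfying

$$f(1/z)=f(z),\qquad f(pz)=(pz^2)^{-d}f(z).$$

This space has dimension $d+1$, and the real elements are those which are real for $|z|=1$. For a basis $h_1,\dots,h_r$ of $\Theta_{r-1}$,

$$(7.1)\quad \det[h_k(v_j)]\doteq\prod_{i<j}v_i^{-1}\theta(v_iv_j^{\pm}).$$

For $f_i\in\Theta_d$ define $\operatorname{Wr}(f_1,\dots,f_N)\in\Theta_{N(d-N+1)}$ as $\det[f_i(v_j)]/\det[h_i(v_j)]$, where $r=N$ and $v_j=q^{j-(N+1)/2}z$.

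**Theorem 7.1** *Let $N\ge2$, $m\ge1$ and $n=Nm$, and let $\lambda$ be the rectangle with $N$ rows and $m$ columns. Assume that $0<q<1$, $0<p<q^{N+m-1}$, and that $\log p/\log q$ is irrational. Let $P=\prod_{j=1}^n\theta(z_jz^\pm)$ be a multiple of a real element of $\Theta_n$, with $q^{1/2}<|z_j|<q^{-1/2}$. Then exactly $d_\lambda$ subspaces $U\subset\Theta_{N+m-1}$ of dimension $N$ have Wronskian proportional to $P$, and all of them are real.*

**Proof**. We go through the earlier argument and supply what has to be changed. Put $D=n-m+N-1$.

*The Wronskian.* Let $f_1,\dots,f_r$ be independent meromorphic functions which acquire a common factor under $z\mapsto pz$. Then $\det[f_i(q^kz)]\not\equiv0$. Otherwise a shortest relation among them with $q$-periodic coefficients, normalized to have one coefficient equal to $1$, would have $p$-periodic coefficients as well, and these would be constant. We shall use this in the following form:

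$$(7.2)\quad \text{if for almost all }u\text{ a nonzero element of the span vanishes at }u,uq,\dots,uq^{s-1},\text{ then }r>s.$$

The nonvanishing also shows that the Wronski map is a linear projection without base points, from the Grassmannian to $\mathbb P(\Theta_n)$. It is therefore finite and flat, and its degree is the degree $d_\lambda$ of the Grassmannian.

Lemmas 2.2 and 2.3 hold with the same proofs. Genericity is now understood modulo $p^{\mathbb Z}$, the space $K$ is the common kernel of the $\ell_j$ in $\Theta_D$, and $Q_1,\dots,Q_N$ are any independent elements of $K$.

*The matrices.* Let $M$ have an orthonormal basis $e_T$ indexed by the standard tableaux of shape $\lambda$. Let $c_i=c_i(T)$ be the content of the box containing $i$, and put $k=c_{i+1}-c_i$. Define

$$R_i(t)e_T=\frac{\theta(q)\theta(q^kt)}{\theta(q^k)\theta(qt)}\,e_T+\frac{q^{1/2}\theta(t)}{\theta(qt)}\Big(\frac{\theta(q^{k+1})\theta(q^{k-1})}{\theta(q^k)^2}\Big)^{1/2}e_{s_iT}.$$

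The second term is absent when $k=\pm1$. Otherwise the radicand is positive, because $p<q^{N+m-1}$. These are the type $A$ face weights of Jimbo, Miwa and Okado [10], which satisfy (3.2). Three consecutive entries of a standard tableau have distinct contents, so restricting to standard tableaux introduces no singular weights.

We have $R_i(t)^*=R_i(\bar t)$, and $R_1$ and $R_{n-1}$ are diagonal. Let $J$ rotate a tableau through $180^\circ$ and reverse its entries. The construction in Section 3 then applies. The statements (3.3)-(3.5), (3.8), (4.2) and Lemma 3.1 remain valid, with $X$ defined modulo $p^{\mathbb Z}$.

Let $Z_je_T=q^{c_j}e_T$. Then $R_i(pt)=qZ_iR_i(t)Z_{i+1}^{-1}$, while $Z_1=1$ and $Z_n=q^{m-N}$. Define $\mathsf T_j$ as the shift $z_j\mapsto pz_j$ followed by multiplication by $q^{j-1}Z_j^{-1}$. We obtain

$$S_i\mathsf T_iS_i=\mathsf T_{i+1}\ \ (0<i<n),\qquad S_0\mathsf T_1S_0=\mathsf T_1^{-1},\qquad S_n\mathsf T_nS_n=q^{2D}\mathsf T_n^{-1},\qquad \pi\mathsf T_j\pi=q^D\mathsf T_{n+1-j}^{-1},$$

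and each $S_i$ commutes with the $\mathsf T_j$ whose variable it does not move. Consequently

$$(7.3)\quad \mathsf T_jY^\nu\mathsf T_j^{-1}=q^{2D\nu_j}Y^\nu.$$

For $\nu=e_j$ the factor agrees with the multiplier of $Q(q^{1/2}/z_j)/Q(q^{1/2}z_j)$ for $Q\in\Theta_D$. So the choice of the $z_j$ modulo $p^{\mathbb Z}$ is immaterial.

*The summation formula.* Let $h_1,\dots,h_n$ be a basis of $\Theta_{n-1}$. Define $\Pi$ by (3.6), with

$$\Delta=\det[h_k(z_j)]\prod_jz_j^{-1}\theta(z_j^2),\qquad \Delta_q=\det[h_k(q^{1/2}z_j)],\qquad F=\prod_j\phi(z_j),$$

$$\phi(z)=\theta(Az)\,\theta(Aq^{m-1}/z)\,\theta(Bq^{N-1}z)\,\theta(B/z).$$

We claim that $\Pi=0$. Since $\phi(pz)=q^{m-N}(pz^2)^{-2}\phi(z)$, formula (7.3) shows that $\Pi$ commutes with every $\mathsf T_j$. The cancellations in Theorem 3.2, together with (7.1), then show that $\Pi$ is holomorphic on $(\mathbb C^*)^n$.

Under $z_j\mapsto pz_j$ the $(T,T')$ entry of $\Pi$ is multiplied by $q^{c_j(T)-c_j(T')}$. Contents determine a tableau, so $\Pi$ is constant and diagonal. It commutes with the $S_i$, so it is a scalar.

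To evaluate this scalar put $z_j=Aq^{m-j}$ for $j\le m$, with $A$ and the other variables in general position. Then $\Delta\ne0$. Apply $\Pi$ to a vector $e_T$ such that $T$ has first row $1,\dots,m$. Since $\phi(z_1)=\phi(1/z_m)=0$, only terms with $\sigma_1=-1$ and $\sigma_m=1$ can contribute.

Such a term has $(\sigma_j,\sigma_{j+1})=(-1,1)$ for some $j<m$. The translation $\sigma/2$ then has a reduced word ending in $S_j$, so the rightmost factor in (3.5) may be taken to be $R_j(z_{j+1}/z_j)$. This factor fixes $e_T$. The zero $\theta(qz_{j+1}/z_j)$ of $\Delta_q(\mathbf z^\sigma)$ is thus not cancelled by a pole, and the term vanishes. This proves the claim.

*The dimension of $K$.* We adapt Riemann's argument for special divisors. Let $\mathbf z$ be generic, let $\mathbf y$ be a joint eigenvalue, and put

$$G_1=\prod_{k=0}^{m-2}\theta(Aq^{k+1/2}z^\pm),\qquad G_2=\prod_{k=0}^{N-2}\theta(Bq^{k+1/2}z^\pm).$$

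The function $(G_2/G_1)(q^{1/2}z)$ equals $\phi(z)$ times a factor invariant under $z\mapsto1/z$. As in (4.1), the identity $\Pi=0$ gives a nonzero $Q\in\Theta_{n-1}$ such that every $\ell_j$ annihilates $QG_2/G_1$. This holds for $A$ and $B$ in general position.

Fix $A$ and vary $B$. By (7.2), the common kernel of the $\ell_j$ in $G_1^{-1}\Theta_{n+N-2}$ has dimension at least $N$. The latter space has dimension $n+N-1$, so some nontrivial combination $\sum\gamma_j\ell_j$ vanishes on it.

Let $\Gamma$ be the space of vectors $\gamma$ for which $\sum\gamma_j\ell_j$ vanishes on $\Theta_D$. Fix $h\in\Theta_{D+1}$ with no zero at the points $q^{\pm1/2}z_j$, and associate with $\gamma\in\Gamma$ the function

$$u\mapsto\sum_j\gamma_j\,\ell_j\big(h(z)/\theta(uz^\pm)\big).$$

Its poles show that it determines $\gamma$. These functions acquire a common factor under $u\mapsto pu$. The combination found above lies in $\Gamma$, and its function vanishes at $u=Aq^{k+1/2}$, $0\le k\le m-2$. Varying $A$ and using (7.2) again, we get $\dim\Gamma\ge m$. Therefore

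$$\dim K\ge D+1-(n-m)=N.$$

Equality holds, since by Lemma 2.3 every $N$-dimensional subspace of $K$ is $U^\dagger$ for some $U$ in a finite fibre.

*Conclusion.* We have now the analogue of Theorem 4.1(i). Part (ii) follows as before, because the Grassmannian is irreducible. Since $p<q^2$, all points with $q^{1/2}<|z_j|<q^{-1/2}$ lie in $X$, and the reality of $P$ provides an involution satisfying (4.3). The first case in the proof of Lemma 4.2 shows that $R_w(\mathbf z)$ is positive definite. The proof of Theorem 4.3 then applies without change.
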